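\documentclass[12pt]{article}
\usepackage{latexsym,a4wide,amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\ebox}{\hfill $\Box$\medskip}
\newcommand{\pr}{\noindent{\bf Proof.}\ }
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Approaching the Moore bound for fixed degree\\ within a polynomial factor by Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a fixed degree $d$ the Moore bound $M(d,k)$ grows like $(d-1)^k$ with the diameter $k$. Random regular graphs miss it by a factor linear in $k$, and no graphs of fixed degree are known to do asymptotically better. The classical families of Cayley graphs miss it by a factor exponential in $k$.

We prove that there is an absolute constant $C$ such that, for every sufficiently large fixed $d$ and all large $k$, there exist Cayley graphs of degree $d$, diameter at most $k$ and order at least $M(d,k)/k^C$. These are Cayley graphs of bounded degree with diameter $\log_{d-1}n+O(\log\log n)$, where $n$ is the order. They also have logarithmic girth.

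\vskip 3mm
\noindent{\em Keywords:} Degree; Diameter; Moore bound; Cayley graph; Magnus embedding; Central extension; Random linear map.
\end{abstract}

\section{Introduction}

A graph of maximum degree $d$ and diameter at most $k$ has no more than $M(d,k)=1+d\sum_{i<k}(d-1)^i$ vertices. The degree-diameter problem asks how close one can get to this Moore bound; see \cite{MS} for a survey. We write $n(d,k)$ for the largest order of such a graph, and $Cay(d,k)$ for the largest order of a Cayley graph of degree $d$ and diameter at most $k$.
\smallskip

For fixed $k$ and $d\to\infty$ much is now known. Cayley graphs with $(1-o(1))M(d,k)$ vertices were found for $k=2$ by \v Siagiov\'a and \v Sir\'a\v n \cite{SS} and for $k=3$ by Bachrat\'y, \v Siagiov\'a and \v Sir\'a\v n \cite{BSS}. Recently Cames van Batenburg and Korsky \cite{CK} proved that $n(d,k)/M(d,k)\to1$ for every $k$, using vertex-transitive graphs built from flags. In their graphs the degree is at least exponential in the diameter.
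\smallskip

For fixed $d$ and $k\to\infty$ the benchmark is still the theorem of Bollob\'as and Fernandez de la Vega \cite{BF} on random regular graphs, which gives $n(d,k)\ge c_dM(d,k)/k$. Equivalently, the diameter can be as small as $\log_{d-1}n+\log_{d-1}\log n+O(1)$. It is natural to ask how much of this survives when symmetry is imposed.
\smallskip

In one direction, it is shown in \cite{E+} that for fixed $d$ vertex-transitive graphs fall short of $M(d,k)$ by more than any given constant, for almost all $k$. In the other, the Cayley graphs of \cite{M+} have order at least $k((d-3)/3)^k$, so that the guaranteed proportion of $M(d,k)$ is roughly $3^{-k}$. The Ramanujan graphs of \cite{LPS} have diameter at most $2\log_{d-1}n+O(1)$, but Sardari \cite{Sa} proved that the bipartite ones have diameter at least $\frac43\log_{d-1}n-O(1)$. The experiments in \cite{Sa,RS} led to the prediction that random Cayley graphs of $PSL_2(p)$ have diameter $(1+o(1))\log_{d-1}n$. Even this would allow a loss of $e^{o(k)}$ against the Moore bound.
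\smallskip

We show that a polynomial loss can be achieved. There are absolute constants $d_0$ and $C$ such that
\[ Cay(d,k)\ge M(d,k)/k^C\qquad\mbox{for every $d\ge d_0$ and all $k\ge k_0(d)$}. \]
Thus, in large fixed degree, Cayley graphs match the diameter of random regular graphs up to the constant in front of $\log\log n$. Our proof does not cover small degrees, and it does not give $C=1$.
\smallskip

The usual argument for random graphs shows that each vertex is missed with probability below $1/n$ and then takes a union bound. Choosing $d$ random elements of a group uses only $O(d\log n)$ random bits, which is too little for this argument to work in the usual way. We therefore choose the group itself at random, in two stages. A random quotient of a metabelian group divides the words of length $k$ evenly into classes, which are still exponentially large. A random quotient of a large central subgroup then reduces the classes to polynomial size. Most of the work goes into showing that neither stage wastes more than a polynomial factor in any class.
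\smallskip

Several ingredients come from elsewhere. The metabelian group is a form of the Magnus embedding \cite{Ma}. Random linear images of arbitrary sets were studied in \cite{A+,DD,Lu}. We need much smaller failure probabilities than are possible for arbitrary sets, and we obtain them from additive properties of ours. We also use the expansion theorem of Bourgain and Gamburd \cite{BG}, the treatment of semidirect products in \cite{ALW}, derandomised squaring \cite{RV,CMR}, and the multiplicity argument of \cite{SX,Go}.
\smallskip

In Section 2 we select a large set of words and attach a flow to each of them. Section 3 deals with these flows modulo a prime, and Section 4 introduces two auxiliary finite groups. Section 5 contains the estimates for random affine maps. The Cayley graphs are assembled in Section 6, and we end with remarks on the limits of the method.

\section{Words, walks and flows}

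An absolute constant $\lambda\in(0,1)$ will be specified in Section 4. We put $\varepsilon=\min\{\frac1{400},\frac1{30}\log\frac1\lambda\}$ and fix a multiple $r$ of $5$ that is large in terms of $\varepsilon$. Both are absolute constants. Throughout, $d$ is sufficiently large, $k$ is sufficiently large in terms of $d$, and
\[ D=d^k. \]
Logarithms are natural, and the constants in $O(\cdot)$ are absolute unless indicated otherwise. An $o(1)$ in an exponent of $D$ is bounded by a function of $d$ that tends to $0$. For example, $e^{O(k)}=D^{o(1)}$.
\smallskip

An integer $J\le\sqrt d$, depending only on $d$, will also be specified in Section 4. Write $d=2rh+\iota$, where $3J$ divides $h$ and $1\le\iota\le6rJ$, and let $m=rh$. Let $F$ be the free product of $\iota$ groups of order $2$ and the free group on the $m$ generators
\[ x_{c,i,j,\kappa},\qquad 1\le c\le r,\quad 1\le i\le h/(3J),\quad 1\le j\le J,\quad \kappa\in\{0,1,2\}. \]
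We call $c$ the {\em class} of the generator. These generators, their inverses and the $\iota$ involutions are the $d$ {\em letters}. All words are reduced.
\smallskip

Let $S:F\to\Z^r$ send each generator of class $c$ to the $c$-th unit vector and each involution to $0$. A word $w$ of length $k$ defines a walk $S_0=0,S_1,\ldots,S_k=S(w)$ in $\Z^r$. Its {\em flow} $\Phi(w)$ is a vector of $m$ Laurent polynomials in $z=(z_1,\ldots,z_r)$, indexed by the generators. A step from $y$ to $y+S(x)$ reading a generator $x$ contributes $z^y$ to the coordinate $x$. The reverse step, reading $x^{-1}$, contributes $-z^y$. Involutions contribute nothing. Then
\begin{equation}\label{cocycle}
\Phi(ww')=\Phi(w)+z^{S(w)}\Phi(w').
\end{equation}

Step $i$ is a {\em cut step} if $\{S_0,\ldots,S_{i-1}\}$ and $\{S_i,\ldots,S_k\}$ are disjoint. The lattice edge it uses is then a {\em cut edge}, and no other step uses this edge. A step is {\em idle} if it reads an involution, or if another step reads the inverse letter on the same edge. Let $\nu_i$ be the number of pairs $a<b$ with $S_a=S_b$, $a\le i$ and $b\ge i-1$. The {\em cost} of step $i$ is $\nu_i+2/d$, plus $2\log d$ if the step is idle. A step that is not a cut step has cost at least $1$.
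\smallskip

Choose distinct primes $n_1,\ldots,n_r\in[\sqrt k,2\sqrt k]$ and let $T=\prod_c\Z/n_c\Z$. A vector $e\in\Z^r$ is {\em admissible} if $|e_c|\le n_c/2$ for all $c$ and $\|e\|_1\ge\log\log k$. For such $e$, let $W_e$ be the set of words of length $k$ with $S_k=e$ that satisfy the following conditions.
\begin{itemize}
\item[(W1)] $\|S_i-ie/k\|_\infty\le\sqrt k/1000$ for all $i$.
\item[(W2)] For every $i$, the first $i$ steps have total cost at most $\varepsilon i+\log k$, and so do the last $i$ steps.
\item[(W3)] No non-zero translation of $\Z^r$ takes more than $k/2$ cut edges to cut edges.
\end{itemize}
By (W2), every word of $W_e$ has at least $0.995k$ cut steps. Replacing the letter at a cut step by another one with the same image under $S$ leaves the word in $W_e$. We use this repeatedly: for a uniformly random $w\in W_e$, given the walk and all other letters, the letters at the cut steps are independent and each is uniform among $h$ possibilities.

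\begin{lem}\label{size}
For every admissible $e$ we have $|W_e|\ge k^{-O(1)}(d-1)^k$.
\end{lem}

\pr In this proof the constants $c,C$ may depend on $d$. The letters of a uniformly random word form a stationary Markov chain, and the increments of the walk have mean zero. The walk is aperiodic, since $x$, $x^{-1}$ and $xb$ are cyclically reduced for every generator $x$ and involution $b$. By the local limit theorem for finite chains \cite{KS}, given the first letter, the probability that $S_n=y$ and that the $n$-th letter is a prescribed one equals $n^{-r/2}(g(y/\sqrt n)+o(1))$, uniformly in $y$. Here $g$ is a positive multiple of a Gaussian density. Hence $\Pr(S_k=e)\ge ck^{-r/2}$.

Condition on $S_k=e$. The same theorem shows that the law of the first $4k/5$ letters has density at most $C$ with respect to the unconditioned law, and likewise for the last $4k/5$ letters. The rescaled process $(S_i-ie/k)/\sqrt k$ converges to a Brownian bridge, uniformly in $e$. Indeed, the local limit theorem gives the finite-dimensional distributions, and the density bound transfers tightness from the unconditioned walk. So (W1) has conditional probability at least $c$. It remains to show that (W2) and (W3) fail with conditional probability tending to $0$.

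We first bound the mean cost of a step in the two-sided stationary chain. Given every second letter, the others are independent, and each is uniform on at least $d-2$ letters. Each of their increments is therefore a step of the simple random walk with probability $1-\xi$, where $\xi=1-2r(h-2)/d$ tends to $0$ as $d\to\infty$. After $n\ge1$ steps, the simple random walk in $\Z^r$ has point probabilities at most $1/(2r)$. They are also $O(n^{-5/2})$ uniformly in $r$, as one sees by projecting to $\Z^5$. Thus
\[ \E\,\nu_i=\sum_{n\ge1}(n+2)\Pr(S_n=0)\le\sum_{n\ge1}(n+2)\min\Big\{\frac1{2r}+\xi,\ O(n^{-5/2})\Big\}, \]
which is less than $\varepsilon/4$ for large $r$ and $d$. A step is idle with probability at most $\iota/d+(\E\,\nu_i+1)/(h-2)$. So the mean cost is less than $\varepsilon/2$.

Next consider $S_a=S_b$ with $b-a>k/4$. The remaining $n=k-(b-a)$ steps must have displacement $e$, so $n\ge\log\log k$. The conditional probability of this event is at most $Cn^{-r/2}$, and there are $n+1$ pairs $(a,b)$ for each $n$. Hence such pairs occur with probability tending to $0$. In their absence, the costs of the first $\lceil k/2\rceil$ steps are determined by the first $4k/5$ letters, and they are bounded by the costs in a two-sided stationary extension of these letters. By the ergodic theorem and the density bound, with probability tending to $1$ the first $i$ steps cost at most $\frac12(\varepsilon i+\log k)-1$ for all $i\le\lceil k/2\rceil$. The same holds at the other end, and (W2) follows.

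If (W3) fails for a translation $y$, then more than $k/4$ cut steps use a translate by $\pm y$ of an earlier cut edge. Specify $y$, the set of cut steps, and $\lceil k/4\rceil$ steps of this kind. A vertex lies on at most two cut edges, so each of these steps has at most four possible directions. The number of such words is therefore at most $k^{O(1)}4^k4^{k/4}(2r+1)^{3k/4}h^k$. As $h\le(d-1)/(2r)$ and $r$ is large, this is an exponentially small proportion of all words. \ebox

A word is not determined by its flow, but two words with the same flow have a great deal in common.

\begin{lem}\label{same}
{\rm (a)} Among the words of $W_e$ with a given flow there are at most $ke^{\varepsilon i}$ different initial segments of length $i$. The same bound holds for final segments of length $i$ starting at a given vertex. In particular, at most $ke^{\varepsilon k}$ words of $W_e$ have a given flow.

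{\rm (b)} Let $w,w'\in W_e$ have the same flow, and call an edge {\em shared} if it is a cut edge of both. There are at least $0.99k$ shared edges, and the two words cross them in the same order, reading the same letters. In each word the $a$-th shared edge is preceded by at most $2(a-1)+4\log k$ steps. The symmetric statement holds from the other end.
\end{lem}

\pr (a) Generate letters at random as follows. With probability $1/d$ choose any letter uniformly. Otherwise choose uniformly among the letters along which the given flow leaves the current vertex with positive value, or arbitrarily if there are none. An idle step is reproduced with probability at least $d^{-2}$. Any other step $i$ is reproduced with probability at least $(1-1/d)/(\nu_i+1)$, because $S_{i-1}$ is visited at most $\nu_i+1$ times. So a segment of cost $s$ is reproduced with probability at least $e^{-s}$, and (W2) gives the claim.

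(b) As $e\ne0$, the support of the flow contains a simple lattice path from $0$ to $e$. Both words use all edges of this path. The path crosses all cut edges of either word, in the same order as the word does, and the flow determines the letters read on them. All but at most $\varepsilon k+\log k$ of the cut edges of $w$ are thus cut edges of $w'$. This proves the first two assertions.

Suppose that the $a$-th shared edge is preceded by $i$ steps in $w$ and by $i'$ steps in $w'$. Of these $i'$ steps, $a-1$ use shared edges and at most $\varepsilon i'+\log k$ are not cut steps. Each of the others uses an earlier edge of the path, which is also used by one of the non-cut steps among the first $i$ steps of $w$. Hence $i'\le a-1+\varepsilon(i+i')+2\log k$. The same bound holds for $i$, and the result follows. \ebox

\section{Flows modulo a prime}

A coordinate of the flow of a word of length $k$ is determined by the walk and by the set of steps that read the corresponding generator or its inverse. So it has only $e^{O(k)}$ possible values. Consider all signed sums of at most $200$ such values, and all expressions
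\[ (A_1-A_2)(A_3-A_4)-(A_5-A_6)(A_7-A_8) \]
in such values. Let $\mathcal N$ consist of those that are non-zero and in which, for each $c$, the exponents of $z_c$ lie in an interval of length at most $n_c-2$. Then $|\mathcal N|=e^{O(k)}$.
\smallskip

The cyclotomic fields of orders $n_1,\ldots,n_r$ are linearly disjoint. Hence a member of $\mathcal N$ remains non-zero when each $z_c$ is replaced by a primitive $n_c$-th root of unity. The norm of the resulting algebraic integer is at most $k^{O(|T|)}$, so it has $k^{O(1)}$ prime divisors. By the Siegel--Walfisz theorem, for any constant $A>0$ there are more than $e^{Ak/2}$ primes $\ell\le e^{Ak}$ with $\ell\equiv1$ mod $|T|$. We can therefore fix such a prime
\[ \ell=e^{O(k)}=D^{o(1)} \]
that divides none of these norms. Let $\rho:\Z[z^{\pm1}]\to\F_\ell$ be a ring homomorphism sending each $z_c$ to an element of order $n_c$. It vanishes on no member of $\mathcal N$. Put
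\[ f(w)=\rho(\Phi(w))\in\F_\ell^m. \]
By (W1), a signed sum of at most $200$ flows of words of $W_e$ vanishes if and only if its image under $\rho$ does. In particular, $f$ separates the flows of words of $W_e$.

\begin{lem}\label{sums}
Let $j\le200$ be even and let $w_1,\ldots,w_j$ be independent and uniform in $W_e$. For all $\alpha_1,\ldots,\alpha_j\in\F_\ell^*$ and $u\in\F_\ell^m$ we have $\Pr(\sum\alpha_if(w_i)=u)\le D^{-0.49j}$.
\end{lem}

\pr By Fourier inversion and H\"older's inequality, the probability is at most
\[ \Pr\Big(\sum(-1)^if(w_i)=0\Big)=\Pr\Big(\sum(-1)^i\Phi(w_i)=0\Big). \]
Condition on everything except the letters at the cut steps. If a lattice edge is used by $n\le j$ of these steps, then a signed sum of $n$ independent basis vectors, each uniform among $h$, must take a prescribed value. A letter chosen exactly once must lie in the support of this value, which has size at most $n$. At most $n/2$ letters are chosen more than once. This has probability at most $h^{n/2}(2n)^n/h^n\le(4j^2/h)^{n/2}$. Different edges are independent, and there are at least $0.99jk$ cut steps. The total probability is thus at most $D^{-0.495j+o(1)}$. \ebox

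By a {\em dilation} we mean a map $\sigma(x)=\alpha x+a$ of $\F_\ell^m$ with {\em ratio} $\alpha\in\F_\ell^*$. For fixed $e$, its {\em domain} is the set of $w\in W_e$ with $\sigma(f(w))\in f(W_e)$. The dilation is {\em popular} if its domain has at least $D^{-0.001}|W_e|$ elements.

\begin{lem}\label{pop}
There are at most $D^{0.05}$ popular dilations, and they have only $k^{O(1)}$ different ratios.
\end{lem}

\pr If $\alpha x+a$ is popular, then $\Pr(f(w')-\alpha f(w)=a)\ge D^{-1.001}$ for independent $w,w'\in W_e$. For fixed $\alpha$, the squares of these probabilities sum to at most $D^{-1.96}$ by Lemma \ref{sums}. So there are at most $\ell D^{0.042}\le D^{0.05}$ popular dilations.

Let $\sigma$ be popular, with ratio $\alpha$. Call a cut step $i$ {\em middle} if $0.01k+1\le i\le0.99k$; there are at least $0.97k$ such steps. Partition $W_e$ into families within which only the letters at the middle steps vary. In one of the families, the domain of $\sigma$ forms a subset $U$ of density at least $D^{-0.001}$. For $w\in U$ choose $w^\sigma\in W_e$ with $f(w^\sigma)=\sigma(f(w))$. Fix $w_0\in U$ and put
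\[ \Delta(w)=\Phi(w)-\Phi(w_0),\qquad\Delta'(w)=\Phi(w^\sigma)-\Phi(w_0^\sigma). \]
Then $\rho(\Delta'(w))=\alpha\rho(\Delta(w))$. Choose $w_1\in U$ and a generator $x_1$ with $\Delta_{x_1}(w_1)\ne0$. For all $w\in U$ and all $x$, the map $\rho$ annihilates
\[ \Delta'_x(w)\Delta_{x_1}(w_1)-\Delta'_{x_1}(w_1)\Delta_x(w). \]
By (W1), the exponents of $z_c$ in this polynomial lie in an interval of length $1.98|e_c|+0.004\sqrt k\le n_c-2$. So the polynomial is zero. Hence there is a rational function $R$ with $\Delta'(w)=R\,\Delta(w)$ for all $w\in U$, and $R\ne0$ since $\alpha\ne0$.

Suppose that $R=nz^y$ is a monomial. The non-zero coefficients of $\Delta(w_1)$ are $\pm1$, so $n$ is an integer with $|n|\le2k$, and $\alpha=n\rho(z^y)$. This leaves at most $4k|T|=k^{O(1)}$ ratios.

Suppose that $R$ is not a monomial. Expand it as a series in decreasing lexicographic order, and let $v_1>v_2$ be its first two exponents. Write the edge of the middle step $i$ as $\{y_i,y_i+S(x)\}$, where $x$ is a generator of class $c_i$. For any $w$ in our family, consider the vector of series $\Psi(w)=\Phi(w_0^\sigma)+R\,\Delta(w)$. Its {\em cell} $(c,y)$ is the vector of coefficients of $z^y$ in the coordinates of class $c$. Assign to step $i$ the cell $(c_i,y_i+v_1)$. Assign to it also the cell $(c_i,y_i+v_2)$, unless the translate of its edge by $v_2-v_1$ is a cut edge. The assigned cells are distinct, and by (W3) there are at least $1.44k$ of them.

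Choose the middle letters at random, in decreasing order of $y_i$. A cell assigned to step $i$ is the sum of a vector determined by the earlier choices and a fixed non-zero multiple of the basis vector of the letter at step $i$. So it vanishes for at most one of the $h$ choices of this letter. If $w\in U$, then $\Psi(w)=\Phi(w^\sigma)$ has at most $k$ non-zero cells, and hence at least $0.22k$ steps have a vanishing cell. This has probability at most $2^k(2/h)^{0.22k}=D^{-0.22+o(1)}$, contradicting the density of $U$. \ebox

\section{Two auxiliary quotients}

The first group supplies a central subgroup that is much larger than its quotient. For $t\ge8$ and $K=GF(2^s)$, let $Q$ be the group of block matrices
\[ \left(\begin{array}{ccc}I_t&a&\mu\\0&g&b\\0&0&I_t\end{array}\right),\qquad g\in SL_3(K),\quad a\in K^{t\times3},\quad b\in K^{3\times t},\quad\mu\in K^{t\times t}. \]
The matrices with $g=1$, $a=0$ and $b=0$ form a central subgroup $Z\simeq K^{t\times t}$, which we write additively. Let $H=Q/Z$. We take $t=\lceil182\varepsilon^{-1}\log d\rceil$ and $s=\lceil25t^{-2}\log_2D\rceil$, so that
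\[ D^{25}\le|Z|\le D^{26}\qquad\mbox{and}\qquad|H|\le|K|^{7t}\le e^{\varepsilon k}. \]
A list of group elements has {\em bias at most} $\theta$ if its average has operator norm at most $\theta$ in every non-trivial irreducible unitary representation.

\begin{lem}\label{bias}
There are an absolute constant $c_0\in(0,1)$ and an integer $J\le\sqrt d$, depending only on $d$, such that $H$ has a list of $J$ elements with bias at most $d^{-c_0}$.
\end{lem}

\pr Let $A$ and $B$ be the abelian normal subgroups of $H$ given by the blocks $a$ and $b$. Take a list of $O(t)$ vectors $v\in\F_2^t$ such that each non-zero linear functional equals $1$ on at least a third of them; a random list will do. Form a list in $H$ consisting of four parts of equal length, using repetitions. The parts contain, respectively, the identity, the images of a fixed finite generating set of $SL_3(\F_2[z])$, the elements $a=v\,(1,0,0)$ of $A$, and their transposes in $B$.

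Suppose that in some non-trivial irreducible representation the average of this list takes a unit vector to a vector of norm at least $1-\xi$. Then the elements of the list move this unit vector by $O(\sqrt\xi)$ in mean square. Since $SL_3(\F_2[z])$ has property (T) (see \cite{BHV}), it is within $O(\sqrt\xi)$ of an $SL_3(K)$-invariant vector $f_0$. The $SL_3(K)$-conjugates of the third part therefore also move $f_0$ by $O(\sqrt\xi)$ in mean square. These conjugates are the elements $vy$ with $y$ a non-zero row vector, and each non-trivial character of $A$ equals $-1$ on at least a sixth of them. For small $\xi$ there is thus a non-zero $A$-invariant vector, so $A$ acts trivially. The same holds for $B$. Then $f_0$ is $H$-invariant, a contradiction. So the bias is bounded away from $1$ by an absolute constant.

Taking all products of a bounded number of entries gives a list of length $t^{O(1)}$ and bias at most $1/4$. We now use derandomised squaring \cite{RV,CMR}. Given a list $(s_i)$ of bias at most $\theta$, take a regular multigraph of degree $\theta^{-O(1)}$ on its index set whose non-trivial normalised eigenvalues have modulus at most $\theta^2$. The products $s_is_j$ along its directed edges have bias at most $2\theta^2$. Iterating gives bias at most $d^{-c_0}$ with a list of length $t^{O(1)}d^{O(c_0)}$. This length is at most $\sqrt d$ if $c_0$ is small. \ebox

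This fixes $J$. Lift the list to $q_1,\ldots,q_J\in Q$, and map $F$ to $Q$ by sending $x_{c,i,j,\kappa}$ to $q_j$ and the involutions to $1$. We write $H(w)$ for the image of $w$ in $H$, and $\mu(w)\in Z$ for the corner block of its image in $Q$. Together they determine the image in $Q$. Put $c_1=c_0/12$.

\begin{lem}\label{central}
Let $w$ be uniform in $W_e$. Then $H(w)$ takes each value with probability between $1/(2|H|)$ and $2/|H|$. Moreover, $|\E\,\psi(\mu(w))|\le D^{-c_1}$ for all but a proportion $D^{-6}$ of the characters $\psi$ of $Z$.
\end{lem}

\pr Condition on everything except the indices $j$ at the cut steps. The image of $w$ in $Q$ is then a product of independent factors. By Lemma \ref{bias}, a stretch containing $n$ cut steps takes each value in $H$ with probability within $d^{-c_0n}$ of $1/|H|$. This proves the first assertion.

The characters of $Z$ are $\psi(\mu)=(-1)^{{\rm Tr}\,{\rm tr}(Y\mu)}$, where $Y\in K^{t\times t}$ and ${\rm Tr}$ is the absolute trace of $K$. The proportion of matrices $Y$ of rank at most $t/2$ is at most $2^t|K|^{-t^2/4}\le D^{-6}$. Suppose that $Y$ has larger rank, and let $\pi$ be an irreducible representation of $Q$ in which $Z$ acts by $\psi$. Conjugation by the block $b$ multiplies a character of the abelian subgroup of blocks $a$ by the character $a\mapsto\psi(ab)$. There are at least $|K|^{3t/2}$ different such multipliers, so $\dim\pi\ge|K|^{3t/2}\ge|H|^{3/14}$.

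Cut $w$ into stretches containing $n=\lceil\log|H|/(c_0\log d)\rceil$ cut steps each, and a remainder. Each stretch takes each value in $H$ with probability at most $2/|H|$. Its average in the induced representation ${\rm Ind}_Z^Q\psi$ is thus an $|H|\times|H|$ matrix of squared Hilbert--Schmidt norm at most $2$. Each $\pi$ as above occurs $\dim\pi$ times in this representation, so the operator norm is at most $(2|H|^{-3/14})^{1/2}\le|H|^{-1/10}$. There are at least $0.99k/n-1$ stretches, and hence the average of $w$ has norm at most $D^{-c_0/11}$. Finally, $\E\,\psi(\mu(w))$ is the sum of the $|H|$ entries in one row of this matrix. \ebox

The second group will separate words with the same flow. The group $PSL_2(\Z)$ contains a free product $\langle u\rangle*\langle y\rangle*\langle s_1\rangle*\langle s_2\rangle*\langle b\rangle$, where $b$ is an involution and the other four factors are infinite cyclic. Put $s_0=1$. Bourgain and Gamburd \cite{BG} proved that the reductions modulo large primes of any finite set generating a non-elementary subgroup of $SL_2(\Z)$ give an expander family. Hence there is an absolute $\lambda\in(0,1)$ such that $(s_0,s_1,s_2)$ has bias at most $\lambda$ in $PSL_2(p)$ for all large primes $p$. This is the constant used in Section 2.
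\smallskip

Give each triple $(c,i,j)$ its own integer $n$ and send $x_{c,i,j,\kappa}$ to $u^nys_\kappa u^{-n}$. Send the involutions to distinct conjugates $u^nbu^{-n}$. This embeds $F$ in $PSL_2(\Z)$. For a prime $p$ we write $P=PSL_2(p)$, and $P(w)$ for the image of $w$. In $P$, the three letters obtained by varying $\kappa$ have bias at most $\lambda$, and so do their inverses.

\begin{lem}\label{sep}
There is a prime $p\in[e^{3\varepsilon k},2e^{3\varepsilon k}]$ with the following property. For all admissible $e$, all $g\in P$ and all $\gamma\in H$, the words $w\in W_e$ with $P(w)=g$ and $H(w)=\gamma$ have at least $k^{-O(1)}|W_e|/(|P||H|)$ different flows.
\end{lem}

\pr The indices $\kappa$ do not affect $H(w)$. Varying them at the cut steps, and using Lemma \ref{central} and $\lambda^{0.99k}\le1/(2|P|)$, we see that there are at least $|W_e|/(4|P||H|)$ such words. By the Cauchy--Schwarz inequality it suffices to prove the following. Let $\mathcal P$ be the set of pairs $(w,w')\in W_e^2$ with equal flows and $H(w)=\gamma$. Then at most $k^{O(1)}|W_e|/(|P||H|)$ pairs in $\mathcal P$ have $P(w)=P(w')=g$.

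For a pair with $n$ shared edges and for $1\le a\le b\le n$, let $v$ and $v'$ be the parts of $w$ and $w'$ strictly between the $a$-th and $b$-th shared edges. Put $\zeta_{ab}=v^{-1}v'\in F$. Partition $\mathcal P$ into families of $3^n$ pairs by varying the indices $\kappa$ on the shared edges, simultaneously in both words. We claim that, for a random pair in one family,
\begin{equation}\label{pair}
\Pr(P(w)=P(w')=g)\le\lambda^n+\frac1{|P|}\sum_{a\le b}\lambda^{a-1+n-b}\Big(\Pr(P(\zeta_{ab})=1)+\frac2p\Big).
\end{equation}

Let $R$ be the right regular representation of $P\times P$, and let $\Pi$ be the projection onto the vectors fixed by the diagonal subgroup. The left side of (\ref{pair}) is a matrix entry of $\E\,R(P(w),P(w'))$. By Lemma \ref{same}(b), this operator is a product of fixed unitary operators and $n$ averages of the form $\Pi+E_i$, where $\|E_i\|\le\lambda$. Expand the product according to the first position $a$ and the last position $b$ at which $\Pi$ is chosen. The term without $\Pi$ has norm at most $\lambda^n$. The term indexed by $(a,b)$ has trace norm at most $\lambda^{a-1+n-b}$ times the expected trace norm of $\Pi R(1,\zeta)\Pi$, where $\zeta=P(\zeta_{ab})$.

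An irreducible representation $\pi\otimes\pi'$ contains a diagonally invariant vector only when $\pi'=\bar\pi$, and then exactly one up to scalars. So the trace norm of $\Pi R(1,\zeta)\Pi$ is
\[ \sum_\pi\dim\pi\,|\chi_\pi(\zeta)|\le(|P|\,|C_P(\zeta)|)^{1/2}. \]
This is at most $|P|$ for $\zeta=1$, and at most $2|P|/p$ otherwise, since then $|C_P(\zeta)|\le p+1$. Every term commutes with left translations, so its entries are bounded by its trace norm divided by $|P|^2$. This proves (\ref{pair}).

We now sum (\ref{pair}) over $\mathcal P$. There are at most $2|W_e|/|H|$ choices of $w$, and at most $ke^{\varepsilon k}$ choices of $w'$ for each. By the choice of $\varepsilon$ and the size of $p$, the terms $\lambda^n$ and $2/p$ contribute $O(|W_e|/(|P||H|))$.

Consider next the terms with $\zeta_{ab}=1$ in $F$, and fix $w$, $a'=a-1$ and $b'=n-b$. By Lemma \ref{same}(b), the word $w'$ consists of an initial segment of length at most $2a'+4\log k$, a segment of $w$, and a final segment of length at most $2b'+4\log k$. By Lemma \ref{same}(a) there are at most $k^{O(1)}e^{2\varepsilon(a'+b')}$ such words. As $\lambda e^{2\varepsilon}<1$, these terms contribute $k^{O(1)}|W_e|/(|P||H|)$.

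The remaining terms have $\zeta_{ab}\ne1$ but $P(\zeta_{ab})=1$. Over all $e$, there are at most $k^{O(1)}e^{\varepsilon k}(d-1)^k$ quadruples $(w,w',a,b)$ with equal flows. The integer matrix of $\zeta_{ab}$ has entries of size $e^{O_d(k)}$, so if $\zeta_{ab}\ne1$ it becomes trivial modulo at most $O_d(k)$ primes. Our interval contains at least $e^{3\varepsilon k}/k$ primes. For one of them, therefore, the number of remaining terms is at most $k^{O(1)}e^{-2\varepsilon k}(d-1)^k$, which is less than $|W_e|/|H|$ by Lemma \ref{size}. Each contributes at most $1/|P|$. \ebox

We fix this prime $p$, and note that $|P||H|=D^{o(1)}$.

\section{Random affine maps}

Let $(x_w)_{w\in W}$ be a finite family of points in a finite vector space over a field $\F$. Let $\varphi$ be a uniformly random affine map from this space to a finite vector space $V$, and put $N=|W|/|V|$. Affinely independent points have independent uniform images under $\varphi$.
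\smallskip

Choose $n$ indices from $W$ independently and uniformly. If the corresponding points are affinely independent, let $L_n$ be the number of $w\in W$ for which $x_w$ lies in their affine span. Otherwise let $L_n=0$.

\begin{lem}\label{moment}
Let $R$ be even, $j\ge2$ and $1\le\Lambda\le N$. Suppose that $\E L_n^{2R}\le\Lambda^{2R}$ for all $n\le R$. Suppose also that every linear combination, with non-zero coefficients, of $j$ independent random points of the family takes each value with probability at most $\xi$. For $v\in V$ and $g:W\to[-1,1]$, put
\[ X=\sum_{\varphi(x_w)=v}g(w)-\frac1{|V|}\sum_{w\in W}g(w). \]
Then $\ \E(X/N)^R\le R\,4^R\big((\Lambda/N)^{R/j}+(|\F|^R|W|\xi)^{1/2}\big)$.
\end{lem}

\pr Write $X=\sum g(w)(1_{\varphi(x_w)=v}-1/|V|)$ and expand $X^R$ as a sum over $R$-tuples of indices. A tuple contributes zero to the expectation if one of its points lies outside the affine span of the others. Consider any other tuple, and let an affine basis chosen from its points have size $n<R$. Multiplying out shows that the tuple contributes at most $2^R|V|^{-n}$ in absolute value. There are at most $2^R$ choices for the positions of the basis, and at most $L_n^{R-n}$ choices for the other indices once the basis is given.

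If $R-n\ge R/j$, these tuples contribute at most $4^RN^n\Lambda^{R-n}\le4^RN^R(\Lambda/N)^{R/j}$.

If $R-n<R/j$, then $n>(j-1)(R-n)$. Each basis point occurs with non-zero coefficient in the expression for one of the other $R-n$ points. So one of these expressions involves at least $j$ basis points. The probability that $n$ random points have an affine combination of this kind in the family is at most $|\F|^R|W|\xi$. By the Cauchy--Schwarz inequality, these tuples contribute at most $4^RN^n\Lambda^{R-n}(|\F|^R|W|\xi)^{1/2}$. Summing over $n$ completes the proof. \ebox

The first stage of the construction will use this lemma with bounded $R$. The second needs $R$ of order $k/\log k$, in the following form.

\begin{lem}\label{cover}
For all $\beta>0$ and $j\ge2$ there is a constant $C'=C'(\beta,j)$ with the following property. Let $Y\subseteq Z$ satisfy $|Y|\le D$ and
\[ |Y\cap(Y+u)|\le D^{-\beta/2}|Y|\qquad\mbox{for all }u\ne0. \]
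Suppose that the sum of $j$ independent uniform points of $Y$ takes each value with probability at most $D^{-5}$. Let $V$ be an $\F_2$-space with $|V|\le|Y|/k^{C'}$, and let $v\in V$. Then a random affine map $\varphi:Z\to V$ satisfies $\Pr(v\notin\varphi(Y))\le D^{-3/2}$.
\end{lem}

\pr Let $R$ be the largest even integer with $k^{3R}\le D^{\beta/2}$. Then $k^R\ge D^{\beta/7}$ and $R=O_{d,\beta}(k/\log k)$. For random points $x_1,\ldots,x_n\in Y$ with $n\le R$, let $\mathcal C$ be the family of sets $I\subseteq\{1,\ldots,n\}$ of odd size at least $3$ with $\sum_{i\in I}x_i\in Y$. Then $L_n\le n+|\mathcal C|$.

If $L_n>k^s$ for an integer $s\ge1$, then $|\mathcal C|>\sum_{i<s}\binom ni$. By the Sauer--Shelah lemma, $\mathcal C$ shatters a set $\{a_1,\ldots,a_s\}$. In particular, there are $I_1,\ldots,I_s\in\mathcal C$ such that $I_i$ meets this set exactly in $a_i$. There are at most $(n2^n)^s$ choices of these data. Fix one, and condition on the points whose indices are not among the $a_i$. The sum $u_i$ of the points indexed by $I_i\setminus\{a_i\}$ is now fixed. If some $u_i$ is zero, the points are affinely dependent and $L_n=0$. Otherwise the events $x_{a_i}+u_i\in Y$ are independent, each of probability at most $D^{-\beta/2}$. Hence
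\[ \E L_n^{2R}\le k^{2R}\sum_{s\ge0}\big(k^{2R}n2^nD^{-\beta/2}\big)^s\le2k^{2R}. \]
Apply Lemma \ref{moment} with $\Lambda=2k$, $g=1$ and $N\ge k^{C'}$, where $C'=2+14j/\beta$. If $v\notin\varphi(Y)$, then $X=-N$. The probability of this is at most $R\,4^R(D^{-2}+2^{R/2}D^{-2})\le D^{-3/2}$. \ebox

\section{Large Cayley graphs of fixed degree}

All the ingredients are now in place.

\begin{thm}\label{main}
There are absolute constants $d_0$ and $C$ such that, for every $d\ge d_0$ and every $k\ge k_0(d)$, there exists a Cayley graph of degree $d$, diameter at most $k$ and order at least $M(d,k)/k^C$. Its girth is at least $c(d)k$, where $c(d)>0$.
\end{thm}

\pr Put $\delta=c_1/4$. Let $V_1$ be an $\F_\ell$-space with $D^{1-\delta}/\ell<|V_1|\le D^{1-\delta}$, and let $\varphi_1:\F_\ell^m\to V_1$ be a random affine map. For admissible $e$ and $v\in V_1$ put
\[ W_{e,v}=\{w\in W_e:\ \varphi_1(f(w))=v\},\qquad N_e=|W_e|/|V_1|=D^{\delta+o(1)}. \]
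By Lemma \ref{sep}, for all $g\in P$ and $\gamma\in H$ we can fix a set $W_e^{g,\gamma}\subseteq W_e$ of at least $k^{-O(1)}|W_e|/(|P||H|)$ words with images $g$ and $\gamma$ and with distinct values of $f$.
\smallskip

{\em The first random map.} Let $R$ be the least even integer with $\delta R\ge9800$, and let $\beta=1/R$ and $j_1=\lceil60/c_1\rceil$. These are absolute constants, and $\beta<0.001$. We claim that $\varphi_1$ can be chosen so that the following hold for all $e$ and $v$.
\begin{itemize}
\item[(i)] Let $\tau$ be one of the following functions on $W_e$: the constant $1$, the indicator of a set $W_e^{g,\gamma}$, the indicator of the domain of a dilation, or $\psi\circ\mu$ for a character $\psi$ of $Z$. Then the sum of $\tau$ over $W_{e,v}$ differs from $|V_1|^{-1}\sum_{W_e}\tau$ by at most $D^{-\beta}N_e$.
\item[(ii)] For no $u\in Z$ are there $j_1$ pairs $(w,w')$ in $W_{e,v}$ with $\mu(w')-\mu(w)=u$ whose $2j_1$ images under $f$ are affinely independent.
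\item[(iii)] No two popular dilations with the same ratio both preserve $\varphi_1^{-1}(v)$.
\end{itemize}

For (i), apply Lemma \ref{moment} to the family $(f(w))_{w\in W_e}$. By Lemmas \ref{same}(a) and \ref{sums} we may take $\Lambda=\ell^Rke^{\varepsilon k}=D^{o(1)}$, $j=200$ and $\xi=D^{-98}$. This gives $\E(X/N_e)^R\le D^{-48}$, so each instance of (i) fails with probability at most $D^{-47}$. At most $\ell D^2$ dilations have non-empty domain, so there are at most $D^{28}$ instances.

For (ii), Lemma \ref{central} and Fourier inversion show that $\mu(w)$ takes each value with probability at most $2D^{-c_1}$. Each instance of (ii) thus fails with probability at most $(2D^{-c_1}N_e^2)^{j_1}\le D^{-30+o(1)}$, and again there are at most $D^{28}$ instances.

By (i), the sets $\varphi_1^{-1}(v)$ are non-empty. If (iii) fails, the difference of the constant terms of the two dilations therefore lies in the kernel of the linear part of $\varphi_1$. By Lemma \ref{pop} this has probability at most $|T|D^{0.1}/|V_1|$, which tends to $0$. The claim follows, and we fix such a map $\varphi_1$.
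\smallskip

{\em The sets to be mapped at the second stage.} Fix $e,v,g,\gamma$. By (i), the set $W_e^{g,\gamma}\cap W_{e,v}$ has at least $k^{-O(1)}N_e/(|P||H|)$ elements. Join two of its words if a popular dilation preserving $\varphi_1^{-1}(v)$ takes the $f$-image of one to that of the other. By (iii) and Lemma \ref{pop}, the resulting graph has maximum degree $k^{O(1)}$. It therefore has an independent set $U$ with
\[ |U|\ge k^{-O(1)}N_e/(|P||H|)=D^{-o(1)}N_e. \]

Given $u\in Z$, take a maximal collection of pairs as in (ii). It has fewer than $j_1$ members. The affine span $\mathcal A$ of their $f$-images, possibly empty, lies in $\varphi_1^{-1}(v)$ and has at most $\ell^{2j_1}$ points. Let $w,w'\in U$ be distinct, with $\mu(w')-\mu(w)=u$. By maximality, either one of $f(w),f(w')$ lies in $\mathcal A$, or $f(w')$ is an affine combination of $f(w)$ and the chosen points in which $f(w)$ has non-zero coefficient. In the latter case $f(w')=\sigma(f(w))$ for one of at most $\ell^{2j_1}$ dilations $\sigma$ determined by the chosen points. Each of them preserves $\varphi_1^{-1}(v)$. Since $U$ is independent, $\sigma$ is not popular, so by (i) its domain contains at most $2D^{-\beta}N_e$ words of $W_{e,v}$. Consequently there is a set $X_u\subseteq U$ of size at most $D^{-\beta+o(1)}N_e$ that meets every such pair $\{w,w'\}$.

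In particular, $\mu$ is injective on $U\setminus X_0$. Let $Y=Y(e,v,g,\gamma)=\mu(U\setminus X_0)$. Then
\begin{equation}\label{Y}
k^{-O(1)}N_e/(|P||H|)\le|Y|\le2N_e,
\end{equation}
and for $u\ne0$ we have $|Y\cap(Y+u)|\le2|X_u|\le D^{-\beta/2}|Y|$.

Let $j_2=\lceil6/\beta\rceil$. By (i) and Lemma \ref{central}, the average of $\psi\circ\mu$ over $W_{e,v}$ has modulus at most $4D^{-\beta}$ for all but a proportion $D^{-6}$ of the characters $\psi$. Also $|W_{e,v}|/|Y|=D^{o(1)}$. By Fourier inversion, the sum of $j_2$ independent points of $Y$ takes each value with probability at most
\[ (|W_{e,v}|/|Y|)^{j_2}\big((4D^{-\beta})^{j_2}+D^{-6}\big)\le D^{-5}. \]
So every set $Y(e,v,g,\gamma)$ satisfies the hypotheses of Lemma \ref{cover}, with the same absolute constants $\beta$ and $j_2$.
\smallskip

{\em The second random map.} Let $V_2$ be the largest $\F_2$-space with $|V_2|\le k^{-C'}\min|Y|$, where $C'=C'(\beta,j_2)$ and the minimum is over all our sets $Y$. There are at most $|T||V_1||P||H||V_2|\le D^{1+o(1)}$ choices of $e,v,g,\gamma$ and a point of $V_2$. By Lemma \ref{cover}, some affine map $\varphi_2:Z\to V_2$ takes every $Y(e,v,g,\gamma)$ onto $V_2$. Let $Z_0$ be the kernel of its linear part. As $Z$ is central, $Z_0$ is normal in $Q$. Define
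\[ G=(V_1\rtimes T)\times P\times Q/Z_0, \]
where $y\in T$ acts on $V_1$ as multiplication by $\rho(z^y)$. By (\ref{cocycle}), the linear part of $\varphi_1$ applied to $f(w)$, together with the class of $S(w)$ in $T$, defines a homomorphism $F\to V_1\rtimes T$. Combining it with the maps of Section 4 gives a homomorphism $F\to G$.

By the choice of $\varphi_2$, every element of $G$ whose $T$-coordinate is represented by an admissible vector is the image of a word of length $k$. Any other element is obtained from one of these by multiplying by at most $\lceil\log\log k\rceil$ letters. So the images of the letters generate $G$, and the Cayley graph has diameter at most $k+\lceil\log\log k\rceil$. By (\ref{Y}) and Lemma \ref{size}, its order is
\[ |G|=|T||V_1||P||H||V_2|\ge k^{-O(1)}\min_e|W_e|\ge k^{-O(1)}(d-1)^k. \]

A non-trivial word of length $n$ has a matrix other than $\pm I$, with entries of size $e^{O_d(n)}$. Since $p\ge e^{3\varepsilon k}$, it remains non-trivial in $P$ whenever $n\le2c(d)k$, for a suitable $c(d)>0$. Hence the graph has degree exactly $d$ and girth greater than $2c(d)k$.

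Finally, we apply the construction with $k-\lceil\log\log k\rceil$ in place of $k$. For large $k$ we have $(d-1)^{\lceil\log\log k\rceil}\le k$ and $M(d,k)\le3(d-1)^k$, so this changes only the absolute constant in the exponent. \ebox

Expressing $k$ in terms of the order gives the following.

\begin{cor}
For every $d\ge d_0$ there is an infinite family of Cayley graphs of degree $d$ whose order $n$ and diameter $k$ satisfy
\[ k\le\log_{d-1}n+C\log_{d-1}\log n, \]
and whose girth is at least a constant multiple of $\log n$. \hfill$\Box$
\end{cor}

\section{Remarks}

The assumption of large degree is used throughout, and most essentially in Section 3. The prime $\ell$ is exponential in $k$, with an exponent independent of $d$, and bounded powers of $\ell$ must be negligible compared with $d^k$. Our argument therefore says nothing about cubic Cayley graphs. We expect Theorem \ref{main} to hold for all $d\ge3$, but have not proved this.
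\smallskip

We have made no attempt to optimise $d_0$ or $C$. It would be interesting to know whether Cayley graphs can reach the value $C=1$ attained by random regular graphs. Groups with a large centre seem ill suited to going further, because all cyclic shifts of a word representing a central element represent the same element. Whether the Moore bound can be approached within a constant factor for some fixed $d\ge3$ remains open, even without any requirement of symmetry.

\end{document}
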